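# Fictitious play is a polynomial-time approximation scheme: matrix games, networks and teams

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every zero-sum matrix game with entries in $[-1,1]$ and at most $N$ actions per player, fictitious play with arbitrary tie-breaking has duality gap $O(\log N/\log T)$ after $T$ rounds. It therefore reaches any fixed accuracy in polynomially many rounds, whereas the Robinson–Shapiro guarantee is exponential in $N$. For zero-sum network games with $q$ actions per player, we determine the worst-case number of rounds for relative accuracy $\varepsilon$: it is $q^{\Theta(1/\varepsilon)}$. For two players, $N^{\Omega(1/\sqrt\varepsilon)}$ rounds can be necessary even without ties. The method also gives a finite-time guarantee for Team-Fictitious Play. On planar and lattice networks, the number of rounds needed for a fixed accuracy per agent is linear in the team size.

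## 1. Introduction

Dönmez, Arslantaş and Sayin (NeurIPS 2024) prove that Team-Fictitious Play asymptotically reaches an approximate team-Nash equilibrium. They give no rate, and they name the obstacle: the rate of ordinary discrete-time fictitious play is itself poorly understood. We address that problem first and then return to teams.

### Setting

A *zero-sum network game* has finitely many players $m$, finite action sets $Z^m$, and payoffs
$$\phi^m(x)=\sum_{\ell\ne m}\phi^{m\ell}(x^m,x^\ell),\qquad \sum_m\phi^m(x)=0\quad\text{for all }x\in Z=\prod_m Z^m .$$
Its *weight* is $W=\sum_m\sum_{\ell\neq m}\|\phi^{m\ell}\|_\infty$. The *gap* of a mixed profile $\xi$ is the sum of the players' gains from deviating. Since the payoffs sum to zero,
$$\operatorname{gap}(\xi)=\sum_m\max_{y^m}\phi^m(y^m,\xi^{-m}).$$
A matrix game with entries in $[-1,1]$ has $W\le2$, and its gap is the duality gap.

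In *fictitious play* (FP), the first profile $x_1$ is arbitrary. In round $t+1$, each player plays a best response to the empirical average $\bar x_t$ of $x_1,\dots,x_t$.

### Previous results

- Robinson (1951) proved that Brown's FP converges in zero-sum matrix games. Shapiro (1958) extracted the rate $O(T^{-1/(2N-2)})$ for $N\times N$ games. This is the best general upper bound I know. It needs exponentially many rounds in $N$ even for a fixed accuracy.
- Karlin (1959) conjectured the rate $O(T^{-1/2})$. Daskalakis and Pan (2014) refuted this with an $\Omega(T^{-1/N})$ example using adversarial ties. Wang (2025) gave an $\Omega(T^{-1/3})$ example without ties.
- The rate $O(T^{-1/2})$ is known for special classes. These include diagonal games with lexicographic tie-breaking (Abernethy, Lai and Wibisono, 2021) and generalized rock-paper-scissors (Lazarsfeld, Piliouras, Sim and Wibisono, 2025).
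- Ewerhart and Valkanova (2020) proved convergence in zero-sum networks. For Team-FP, the source paper proves an asymptotic bound only.

I could not search the literature, so attributions and novelty claims reflect my recollection.

### New results

**Theorem 1 (upper bound).** Consider a zero-sum network game of weight $W$ with at most $q$ actions per player, where $q\ge8$. Every run of FP, with any tie-breaking, satisfies
$$\operatorname{gap}(\bar x_T)\le \frac72\,W\,\frac{\ln q}{\ln T}\qquad(T\ge2).$$
In particular, in a matrix game with entries in $[-1,1]$ and at most $N\ge 8$ actions per player, the duality gap is at most $\varepsilon$ for all $T\ge N^{7/\varepsilon}$.

Shapiro's bound remains better for a fixed game as $T\to\infty$. Theorem 1 changes the dependence on the size of the game from exponential to polynomial. Its logarithmic form is unavoidable.

**Theorem 2 (matching lower bound).** Let $q\ge8$ and $0<\varepsilon\le1/80$. There is a zero-sum network game with $O(1/\varepsilon)$ players and at most $q$ actions each, and a run of FP, such that $\operatorname{gap}(\bar x_T)>\varepsilon W$ at some time $T\ge q^{1/(80\varepsilon)}$.

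Thus the worst-case time after which FP guarantees a gap of at most $\varepsilon W$ is $q^{\Theta(1/\varepsilon)}$.

**Theorem 3 (two players, no ties).** Let $k\ge1$ and $M\ge2$ be integers. There is a symmetric zero-sum matrix game with $2k(M-1)+3$ actions and entries in $[-1,1]$, and an initial profile, such that throughout the first $M^k$ rounds all best responses are unique and the gap is at least $2/(2k+1)^2$.

Consequently, if $\varepsilon\le1/64$ and $N\ge1/\varepsilon$, FP can need $N^{1/(8\sqrt\varepsilon)}$ rounds to first reach gap $\varepsilon$ in a game with at most $N$ actions.

Taking $M=2$ rules out every bound of the form $\operatorname{poly}(N)\,T^{-c}$ with constant $c>0$, under every tie-breaking rule.

The result for teams, Theorem 4, is stated in Section 5.

## 2. The upper bound

The proof compares the best-response value with its own past at all time lags simultaneously. With suitable weights, the zero-sum condition turns the resulting sum into a Hilbert transform.

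### 2.1 A skew-symmetric form

For $x,y\in Z$, put
$$a(y,x)=\sum_m\phi^m(y^m,x^{-m}).$$
Then $a(x,x)=0$. Let each player independently choose $x^m$ or $y^m$ with probability $1/2$. The expected total payoff is zero, and by pairwise separability it equals
$$\tfrac14\,[a(x,x)+a(x,y)+a(y,x)+a(y,y)].$$
Hence $a(y,x)=-a(x,y)$.

Identify profiles with point masses, and extend $a$ bilinearly to the set $\Delta(Z)$ of distributions on $Z$. The gap of the marginals of $\xi\in\Delta(Z)$ is then $\operatorname{gap}(\xi)=\max_y a(y,\xi)$.

Say that $a$ has *type $(W,q)$* if
$$a(y,x)=\sum_\alpha f_\alpha(y,\chi_\alpha(x)),\qquad \sum_\alpha\|f_\alpha\|_\infty\le W,$$
where each map $\chi_\alpha$ takes at most $q$ values. This implies $|a|\le W$. The games of Theorem 1 have this type, with $\alpha=(m,\ell)$ and $\chi_\alpha(x)=x^\ell$.

### 2.2 A bound for arbitrary sequences

For finitely supported $g:\mathbb Z\to\mathbb R$, define $\mathcal Hg(t)=\sum_{r\ne t}g(r)/(t-r)$. We use M. Riesz's theorem, with the sharp constant of Bañuelos and Kwaśnicki (*Duke Math. J.*, 2019). If $1<p\le2$ and $1/p+1/P=1$, then
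$$\|\mathcal Hg\|_p\le\pi\cot\Big(\frac{\pi}{2P}\Big)\|g\|_p\le 2P\|g\|_p. \tag{1}$$
The classical bound $O(P)$ would give the same results with other constants.

**Lemma A.** Let $a$ be skew-symmetric of type $(W,q)$, with $q\ge8$. For all $x_1,\dots,x_T\in\Delta(Z)$,
$$\sum_{1\le r<t\le T}\frac{a(x_t,x_r)}{t-r}\le e\,WT\ln q .$$

*Proof.* Let $g_{\alpha,c}(r)$ be the probability under $x_r$ that $\chi_\alpha=c$, and set it to zero for $r\notin[1,T]$. By skew-symmetry, the left side equals
$$\frac12\sum_{r\ne t}\frac{a(x_t,x_r)}{t-r}
=\frac12\sum_\alpha\sum_c\sum_{t=1}^T f_\alpha(x_t,c)\,\mathcal Hg_{\alpha,c}(t). \tag{2}$$

Fix $\alpha$ and put $n_c=\sum_r g_{\alpha,c}(r)$, so that $\sum_c n_c=T$. Take $P=\ln q\ge2$. Since $0\le g_{\alpha,c}\le1$, we have $\|g_{\alpha,c}\|_p\le n_c^{1/p}$. Hölder's inequality, (1) and concavity give
$$\sum_c\sum_{t=1}^T|\mathcal Hg_{\alpha,c}(t)|
\le 2P\,T^{1/P}\sum_c n_c^{1/p}
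\le 2P\,T\,q^{1/P}=2eT\ln q .$$
Substituting in (2) proves the lemma. ∎

### 2.3 The main inequality

For the application to teams, we allow random, regularized and inexact responses. Let $R:\Delta(Z)\to[0,\bar R]$ be continuous, and define
$$\operatorname{err}(\mu,\xi)=\max_{\mu'\in\Delta(Z)}\{a(\mu',\xi)+R(\mu')\}-a(\mu,\xi)-R(\mu).$$

**Proposition B.** Let $a$ be as in Lemma A and let $T\ge2$. Let $x_1,\dots,x_T$ be random elements of $\Delta(Z)$ adapted to a filtration $(\mathcal F_t)$. Put $\eta_1=0$, and for $t\ge2$ put
$$y_t=\mathbb E[x_t\mid\mathcal F_{t-1}],\qquad \eta_t=(t-1)\operatorname{err}(y_t,\bar x_{t-1}).$$
Then
$$\mathbb E\operatorname{gap}(\bar x_T)\le\bar R+\frac1{\ln T}\Big(\frac72W\ln q+\frac1T\sum_{t=1}^T\mathbb E\eta_t\Big).$$

*Proof.* Define
$$V_s=\max_\mu\sum_{r=1}^s\big(a(\mu,x_r)+R(\mu)\big),$$
with $V_s=0$ for $s\le0$. The choice $\mu=y_t$ falls short of $V_{t-1}$ by exactly $\eta_t$. It is also a feasible choice in every earlier maximum. Hence, for every $j\ge1$,
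$$V_{t-1}-V_{t-1-j}\le\eta_t+\sum_{r=\max(1,t-j)}^{t-1}\big(a(y_t,x_r)+\bar R\big).$$
For $t=1$ both sides are zero.

Multiply by $1/(j(j+1))$ and sum over $j\ge1$ and $1\le t\le T$. We use the identity $\sum_{j\ge u}1/(j(j+1))=1/u$. On the left, $V_s$ receives the coefficient
$$1-\sum_{j=1}^{T-1-s}\frac1{j(j+1)}=\frac1{T-s}.$$
On the right, the pair $r<t$ occurs exactly when $j\ge t-r$. Writing $H_T=\sum_{j=1}^T1/j$, we obtain
$$\sum_{s=0}^{T-1}\frac{V_s}{T-s}\le\sum_{t=1}^T\eta_t+\sum_{1\le r<t\le T}\frac{a(y_t,x_r)}{t-r}+TH_T\bar R. \tag{3}$$

Since $R\ge0$ and $|a|\le W$, we have $V_s\ge T\operatorname{gap}(\bar x_T)-W(T-s)$. The left side of (3) is therefore at least $TH_T\operatorname{gap}(\bar x_T)-WT$.

For $r<t$, we have $\mathbb E\,a(y_t,x_r)=\mathbb E\,a(x_t,x_r)$. Taking expectations in (3) and applying Lemma A gives
$$TH_T\,\mathbb E\operatorname{gap}(\bar x_T)\le TH_T\bar R+WT(1+e\ln q)+\sum_t\mathbb E\eta_t .$$
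Finally, $H_T\ge\ln T$ and $1+e\ln q\le\frac72\ln q$. ∎

**Proof of Theorem 1.** Regard the run as a deterministic sequence and take $R=0$. Then $y_t=x_t$ maximizes $a(\cdot,\bar x_{t-1})$, so every $\eta_t$ is zero. Apply Proposition B. ∎

**Alternating updates.** Suppose that the column player of a matrix game also sees the current row before responding. Then $\eta_t\le2$, so the gap is at most $(7\ln N+2)/\ln T$.

**A dimension-free bound.** Suppose two players choose $u$ and $v$ from compact subsets of Euclidean unit balls, with payoff $\langle u,Av\rangle$ and $\|A\|_{\rm op}\le1$. The sum in Lemma A becomes $\sum_{r\ne t}\langle u_t,Av_r\rangle/(t-r)$. By Cauchy–Schwarz and (1) with $p=2$, applied in each coordinate, it is at most $\pi T$. The same proof bounds the gap of FP by $(2+\pi)/\ln T$ in every dimension.

## 3. Proof of Theorem 2

We build a chain of players whose time scales increase by a factor $M$. Each player inside the chain wins at matching pennies against the faster level below and loses to the slower level above. The winnings accumulate at the top.

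### 3.1 One level

Fix $M\ge2$. For $i\in\mathbb Z_{2M}=\{0,\dots,2M-1\}$, define
$$\sigma(i)=(-1)^i,\qquad h(i)=(-1)^{\lfloor i/M\rfloor},\qquad u(i)=i\bmod M.$$
With indices taken modulo $2M$, set
$$J(i,j)=h(i)h(j)\operatorname{sgn}(u(i)-u(j))+\mathbf 1_{j=i-1}-\mathbf 1_{j=i+1},$$
$$\Gamma(i,j)=J(i,j)+\sigma(i)\sigma(j)-h(i)h(j).$$
The matrix $J$ is skew-symmetric, $|J|\le2$, and $\Gamma(i,i)=0$.

**Lemma C.** There is a function $U:\mathbb Z_{2M}^2\to[-2M,0]$ such that, for all $i,j$,
$$U(i,j+1)-U(i,j)=\Gamma(i,j),\qquad U(j,j)=U(j,j+1)=0.$$

*Proof.* We have $\Gamma=\Gamma_1+\Gamma_2$, where
$$\Gamma_1(i,j)=-2h(i)h(j)\mathbf 1_{u(j)>u(i)},$$
$$\Gamma_2(i,j)=\sigma(i)\sigma(j)-\mathbf 1_{j=i}+\mathbf 1_{j=i+M}+\mathbf 1_{j=i-1}-\mathbf 1_{j=i+1}.$$
Read row $i$ in the order $j=i+1,\dots,i+2M-1$.

The nonzero entries of $\Gamma_1$ are $M-1-u(i)$ copies of $-2$, followed by equally many copies of $2$. Its partial sums therefore lie in $[-2M+2,0]$ and end at zero.

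For $1\le s\le 2M-1$, the first $s$ entries of $\Gamma_2$ sum to
$$-\mathbf 1_{s\text{ odd}}+\mathbf 1_{s\ge M}+\mathbf 1_{s=2M-1}-1.$$
This lies in $[-2,0]$ and vanishes at $s=2M-1$.

Thus every row of $\Gamma$ sums to zero, and $U(i,i+s)=\sum_{r=0}^{s-1}\Gamma(i,i+r)$ is well defined and has the stated properties. ∎

### 3.2 The game

Fix $k\ge1$. There are two sides, each with one player at every level $l=0,\dots,k+1$.

- Level $0$ has actions $+,-,*$, with $h(\pm)=\pm1$.
- Levels $1,\dots,k$ have action set $\mathbb Z_{2M}\cup\{*\}$.
- Level $k+1$ has actions $\mathrm{wait}$ and $\mathrm{go}$, with $\sigma(\mathrm{wait})=0$ and $\sigma(\mathrm{go})=1$.

Let $T_0=4M^k$, and put $v_l(i)=M^{l-1}U(i,0)/T_0$ for $1\le l\le k$. The functions $J,\sigma,h,v_l$ are defined to be zero whenever an argument is $*$. Note that $v_l\le0$ and $\sum_l\|v_l\|_\infty\le1$.

When the opposite side plays $z=(z_0,\dots,z_{k+1})$, action $i$ at level $l$ earns $g_l(i,z)$, where
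$$\begin{aligned}
g_0(i,z)&=-h(i)\sigma(z_1),\\
g_l(i,z)&=J(i,z_l)+\sigma(i)h(z_{l-1})-h(i)\sigma(z_{l+1})+\mathbf 1_{z_{k+1}=\mathrm{wait}}\,v_l(i)\qquad(1\le l\le k),\\
g_{k+1}(i,z)&=\sigma(i)h(z_k)-\mathbf 1_{i=\mathrm{wait}}\sum_{l=1}^k v_l(z_l).
\end{aligned}$$
Every term involves two players and cancels against a term on the opposite side. So this is a zero-sum network game, and $W\le8(k+1)$.

### 3.3 The run

Both sides play identically. We check that each prescribed action maximizes the cumulative payoff against past play.

**The first $T_0$ rounds.** The top level plays $\mathrm{wait}$ and all other levels play $*$. The prescribed actions earn zero and no action earns more, so this is a run of FP. At the end of this phase, action $i\in\mathbb Z_{2M}$ at level $l\in[1,k]$ has cumulative payoff $M^{l-1}U(i,0)$. All other cumulative payoffs are zero.

**The next $M^k$ rounds.** Index these rounds by $t=0,\dots,M^k-1$. Level $0$ plays $(-1)^t$, the top level plays $\mathrm{go}$, and level $l\in[1,k]$ plays $\lfloor t/M^{l-1}\rfloor\bmod 2M$. The resulting profile $z$ satisfies
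$$h(z_l)=(-1)^{\lfloor t/M^l\rfloor}=\sigma(z_{l+1})\qquad(0\le l\le k).$$

- At level $l\in[1,k]$, action $i\ne *$ therefore earns $\Gamma(i,z_l)$. Let $\gamma$ be the fractional part of $t/M^{l-1}$. By Lemma C, the cumulative payoff of $i$ just before step $t$ is
$$M^{l-1}\big[(1-\gamma)U(i,z_l)+\gamma U(i,z_l+1)\big].$$
This is at most zero, with equality for $i=z_l$. Action $*$ has cumulative payoff zero.
- At level $0$, all cumulative payoffs are zero before even steps. Before odd steps, the actions $+,-,*$ have cumulative payoffs $-1,1,0$.
- At the top level, $\mathrm{go}$ has cumulative payoff $t$, and $\mathrm{wait}$ has at most $t$.

Every prescribed action is thus a best response.

At time $T=5M^k$, each top player has an action with cumulative payoff $M^k$, and every other player has one with cumulative payoff zero. Hence $\operatorname{gap}(\bar x_T)\ge2/5$.

Now take $M=\lfloor(q-1)/2\rfloor\ge\sqrt q$ and $k=\lceil1/(20\varepsilon)\rceil-2\ge1/(40\varepsilon)$. Then $\varepsilon W\le8\varepsilon(k+1)<2/5$ and $T\ge q^{1/(80\varepsilon)}$. ∎

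## 4. Proof of Theorem 3

We make FP run a base-$M$ counter. The recursive reuse of a smaller game is in the spirit of Daskalakis and Pan. As I recall, Wang also removes ties by adding an initial action.

Let $S$ be a finite ordered set of actions with first element $o$, and let $A$ be a skew-symmetric matrix on $S$. After a word of actions with count vector $z$, define the *deficit* of action $i$ as $z_o-(Az)_i$. Playing $x$ increases this deficit by $\mathbf 1_{x=o}-A(i,x)$.

Call a word *admissible* if:

1. all deficits are nonnegative after every prefix;
2. each letter is the first action in the order whose deficit is zero just before that letter is played;
3. all final deficits are positive.

**Lemma D.** Let $l\ge0$, $\kappa=2l+1$ and $E=M^l$. There is a skew-symmetric matrix on $1+2l(M-1)$ actions, with entries bounded by $\kappa$ in absolute value, and an admissible word $\mathsf w$ such that:

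- $\mathsf w$ contains exactly $E$ copies of $o$;
- all final deficits are at most $\kappa E$;
- every prefix has length at most $\kappa$ times its number of copies of $o$.

*Proof.* For $l=0$, take $A=0$ and $\mathsf w=o$.

Suppose that $S,A,\mathsf w$ work for $l$. Let $z$ be the count vector of $\mathsf w$, and let $d=E\mathbf 1-Az$ be its vector of final deficits. Skew-symmetry gives $z^\top d=E|\mathsf w|$. Put $\theta=2+|\mathsf w|/E\le\kappa+2$.

Append new actions after $S$, in the order $b_1,c_1,\dots,b_{M-1},c_{M-1}$. Define
$$A(c_j,o)=1,\qquad A(x,b_j)=\frac{d_x}{E}+\mathbf 1_{x=o}\quad(x\in S),\qquad A(b_i,c_j)=\theta\,\mathbf 1_{i\ge j}.$$
Complete the matrix by skew-symmetry, and set all remaining new entries to zero. All entries are bounded by $\kappa+2$. The new word is
$$\mathsf w'=\mathsf w\;c_1^E\,b_1^E\;\mathsf w\;c_2^E\,b_2^E\;\cdots\;c_{M-1}^E\,b_{M-1}^E\;\mathsf w ,$$
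where a superscript denotes repetition.

Let $e_o$ be the unit vector at $o$. The segments of $\mathsf w'$ change the deficits as follows.

| Segment | Actions in $S$ | $b_i$ | $c_i$ |
|---|---|---|---|
| $\mathsf w$ | $+d$ | $+\theta E$ | $0$ |
| $c_j^E$ | $+Ee_o$ | $-\theta E\,\mathbf 1_{i\ge j}$ | $0$ |
| $b_j^E$ | $-d-Ee_o$ | $0$ | $+\theta E\,\mathbf 1_{i\le j}$ |

The first row uses $2E+z^\top d/E=\theta E$. During $\mathsf w$, the deficits of the $b_i$ only increase and those of the $c_i$ stay constant. During the other segments, all deficits change linearly.

By induction on $j$, the deficits just after the $j$th copy of $\mathsf w$ are:

- $d$ on $S$;
- $(j-i)\theta E$ for both $b_i$ and $c_i$, when $i<j$;
- $\theta E$ for $b_i$ and zero for $c_i$, when $i\ge j$.

If $j<M$, the first action with zero deficit is now $c_j$. It remains so for exactly $E$ steps, until $b_j$ reaches zero. Then $b_j$ is the first such action for exactly $E$ steps, until all of $S$ reaches zero simultaneously. Since $S$ precedes the new actions, the next copy of $\mathsf w$ obeys condition 2. No deficit ever becomes negative.

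After the $M$th copy, all deficits are positive and at most $(\kappa+2)ME$. Each inserted segment $c_j^Eb_j^E$ has length $2E$ and follows a complete copy of $\mathsf w$, which contains $E$ copies of $o$. This gives the prefix bound with $\kappa+2$. ∎

Apply the lemma with $l=k$, so that $\kappa=2k+1$, and add two more actions.

First add $v$, last in the order, with $A(v,o)=1$ and $A(v,i)=0$ for the other existing actions. Its deficit is zero after every prefix of $\mathsf w$.

Then add a starting action $s$, with $A(i,s)=1-\delta_i$ for $i\neq s$. Choose the numbers $\delta_i\in(0,1/2]$ to be strictly increasing along the order and smaller than every positive deficit that occurs along $\mathsf w$. Complete $A$ by skew-symmetry.

Start both players at $s$. Suppose both have played $s$ followed by a prefix of $\mathsf w$ with count vector $z$. For either player, action $s$ then has nonpositive cumulative payoff, and each $i\ne s$ has cumulative payoff
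$$z_o+1-\operatorname{deficit}(i)-\delta_i.$$
By admissibility, the next letter of $\mathsf w$ is the unique best response. So both players follow $s\mathsf w$.

After $t\le|\mathsf w|+1$ rounds, action $v$ has cumulative payoff at least $(t-1)/\kappa+1/2\ge t/\kappa$. In the normalized game $A/\kappa$, the gap is therefore at least $2/\kappa^2$. Since $|\mathsf w|\ge M^k$, the first claim follows.

For the second claim, take $k=\lfloor1/(2\sqrt\varepsilon)\rfloor-1\ge1/(4\sqrt\varepsilon)$ and $M=\lceil\sqrt N\rceil$. Then $2/\kappa^2>\varepsilon$, the game has at most $(\sqrt N-2)\sqrt N+3\le N$ actions, and $M^k\ge N^{1/(8\sqrt\varepsilon)}$. ∎

## 5. Team-Fictitious Play

### 5.1 Model and result

In a *zero-sum potential team game*, each player $m$ of a zero-sum network game is a team of $n_m$ agents, and $Z^m$ is the product of their action sets. When one agent changes action, its own payoff changes by the same amount as its team's potential $\phi^m$. Our gap is exactly the *team-Nash gap* of the source paper.

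Team-FP with temperature $\tau>0$ and the standard step size works as follows. In round $t+1$, one uniformly random member of each team revises its action, and the others repeat theirs. A revising agent $i$ in team $m$ chooses action $c$ with probability proportional to
$$\exp\big(\phi^m(c,x_t^{m,-i},\bar x_t^{-m})/\tau\big).$$

Let $n=\sum_m n_m$ and $\bar n=\max_m n_m$, and suppose that each agent has at most $b\ge2$ actions. Assume that an agent's own action changes its payoff by at most $1$, and that $\tau\ln b\le1$. Both conditions can be arranged by rescaling the payoffs and $\tau$ together.

The *internal graph* $G$ joins two teammates if the gain of one from changing its action can depend on the action of the other. It has no edges between teams.

**Theorem 4.** Suppose that $a$ has type $(W,q)$, with $q\ge8$. Let $B\ge2$ and $K\ge1$ be integers such that deleting at most $n/B$ vertices from $G$ leaves components of size at most $K$. Then, from every initial profile and for every $T\ge3B^3e^{2K/\tau}\,\bar n$, Team-FP satisfies
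$$\mathbb E\operatorname{gap}(\bar x_T)\le\tau\ln|Z|+\frac{\frac72W\ln q+9n}{\ln B}.$$

Every game satisfies the graph hypothesis with $K=\bar n$ and any $B$. This gives a finite-time version, in expectation, of the source paper's bound $\tau\ln|Z|$.

The theorem says more for local interactions. Suppose that $b$ is fixed and that the potentials consist of $O(n)$ bounded terms in total, each involving a bounded number of opposing agents. Then $W=O(n)$ and $q=O(1)$. If $G$ is planar, the Lipton–Tarjan separator theorem allows $K=O(B^2)$. For finite-range interactions on boxes in $\mathbb Z^D$, cutting into smaller boxes allows $K=O(B^D)$.

In these cases, taking $\tau=\varepsilon/(2\ln b)$ and $B=e^{O(1/\varepsilon)}$ gives expected gap at most $\varepsilon n$ after $O_\varepsilon(\bar n)$ rounds. No rapid-mixing assumption is needed, and the pattern of links between teams is unrestricted.

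### 5.2 Notation

Write $D$ for relative entropy. Put $\lambda=1/\tau+\ln b$ and $C=e^{K/\tau}$, so that $\tau\lambda\le2$. Let $S_m$ be the set of deleted agents in team $m$.

For beliefs $\xi$, define the Gibbs distribution $\nu^m_\xi\propto\exp(\phi^m(\cdot,\xi^{-m})/\tau)$ on $Z^m$. An agent's revision rule is the conditional law of its action under $\nu^m_{\bar x_t}$, given its teammates' actions. All such conditional probabilities are at least $e^{-\lambda}$. Hence, under $\nu^m_\xi$, any assignment of actions to $r$ agents has probability at least $e^{-\lambda r}$.

Let $R(\mu)$ be $\tau$ times the sum of the Shannon entropies of the team marginals $\mu^m$. Then we may take $\bar R=\tau\ln|Z|$, and the Gibbs variational identity gives
$$\operatorname{err}(\mu,\xi)=\tau\sum_mD(\mu^m\|\nu^m_\xi)\le2n. \tag{4}$$
In particular, $\operatorname{err}$ is convex in $\mu$.

The function $a(\cdot,\xi)$ has oscillation at most $n$, and $a(\xi,\xi)=0$. Thus $0\le\operatorname{gap}\le n$, and
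$$|\operatorname{err}(\mu,\xi')-\operatorname{err}(\mu,\xi)|\le2n\gamma\qquad\text{if }\xi'=(1-\gamma)\xi+\gamma\zeta,\quad\zeta\in\Delta(Z). \tag{5}$$

### 5.3 Teams track their smoothed best response

We track free energy instead of waiting for the team to mix. This idea goes back to Holley (1971). The comparison with the uniform law below is due to Holley and Stroock (1987).

**Lemma E.** Let $\nu=\nu^m_\xi$ and $\mu\in\Delta(Z^m)$. For each member $i$ of team $m$, put $I_i=D(\mu\|\nu)-D(\mu_{-i}\|\nu_{-i})$, where $-i$ denotes the marginal on the other members. Then
$$D(\mu\|\nu)\le\lambda|S_m|+C\sum_iI_i .$$

*Proof.* Write $\operatorname{Ent}_\rho f=\mathbb E_\rho[f\ln f]-\mathbb E_\rho f\,\ln\mathbb E_\rho f$. We use two standard facts (Boucheron, Lugosi and Massart, *Concentration Inequalities*, Chapter 4).

- (a) $\operatorname{Ent}_\rho f=\inf_{c>0}\mathbb E_\rho[f\ln(f/c)-f+c]$, and the integrand is nonnegative.
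- (b) If $\rho=\bigotimes_j\rho_j$, then $\operatorname{Ent}_\rho f\le\sum_j\mathbb E_\rho\operatorname{Ent}_{\rho_j}f$.

Let $f=\mu/\nu$. The chain rule gives $I_i=\mathbb E_\nu\operatorname{Ent}_{\nu(\cdot\mid x_{-i})}f$ and
$$D(\mu\|\nu)=D(\mu_{S_m}\|\nu_{S_m})+\mathbb E_\nu\operatorname{Ent}_{\nu(\cdot\mid x_{S_m})}f .$$
The first term on the right is at most $\lambda|S_m|$.

Once $x_{S_m}$ is fixed, the potential is additive over the remaining components of $G$. So $\nu(\cdot\mid x_{S_m})$ is a product over these components. By (b), it suffices to bound the entropy on each component with all other coordinates fixed.

The conditional law $\rho$ on a component satisfies $\max\rho/\min\rho\le C$. Let $\omega$ be the uniform law on the joint actions of that component. Then
$$\operatorname{Ent}_\rho f\le\max(\rho/\omega)\operatorname{Ent}_\omega f
\le\max(\rho/\omega)\sum_i\mathbb E_\omega\operatorname{Ent}_{\omega_i}f
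\le C\sum_i\mathbb E_\rho\operatorname{Ent}_{\rho(\cdot\mid x_{-i})}f,$$
where $i$ ranges over the component. The first step uses (a), the second uses (b), and the third uses (a) for each fixed $x_{-i}$. Averaging over the other coordinates and summing over components proves the lemma. ∎

**Lemma F.** Let $s,w\ge1$, and let $\mu_w$ be the law of $x_{s+w}$ given the history $\mathcal F_s$. Then
$$\operatorname{err}(\mu_w,\bar x_s)\le2n\Big(e^{-w/(C\bar n)}+\frac1B+\frac{Cw}{s}\Big).$$

*Proof.* Condition on $\mathcal F_s$ and fix a team $m$. Let $\nu=\nu^m_{\bar x_s}$, and let $D_j$ be the relative entropy of the law of $x^m_{s+j}$ with respect to $\nu$. Then $D_0\le\lambda n_m$.

For $j<w$, we have $\bar x_{s+j}=(1-\gamma)\bar x_s+\gamma\zeta$ for some $\zeta\in\Delta(Z)$ and $\gamma\le w/s$. Whatever the intervening history, each revision probability is therefore at most $e^{2w/(\tau s)}$ times the corresponding conditional probability under $\nu$. This bound survives averaging over histories with the same current teammates' actions.

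The revising agent is chosen independently of the past. If it is $i$, the marginal law of its teammates is unchanged. By the chain rule, the new relative entropy is then at most $D_j-I_i+2w/(\tau s)$, where $I_i$ refers to the law of $x^m_{s+j}$. Convexity and Lemma E give
$$D_{j+1}\le\Big(1-\frac1{Cn_m}\Big)D_j+\frac{\lambda|S_m|}{Cn_m}+\frac{2w}{\tau s}.$$
Iterating,
$$D_w\le\lambda n_me^{-w/(C\bar n)}+\lambda|S_m|+\frac{2Cn_mw}{\tau s}.$$
Multiply by $\tau$, sum over teams, and use (4). ∎

### 5.4 Proof of Theorem 4

Put $w=\lceil C\bar n\ln B\rceil\le C\bar nB$ and $L=\lfloor T/B\rfloor$. The hypothesis on $T$ gives $L\ge2BCw$.

Divide the first $BL$ rounds into $B$ blocks of length $L$. Let $X_g$ be the empirical distribution of block $g$, and let $Y_g$ be its conditional mean given the history before that block.

Fix $g\ge2$ and put $s_0=(g-1)L$. Consider a round $t$ in block $g$ with $s:=t-w\ge s_0$. Then $s\ge L$ and $(s-s_0)/s\le1/g$. By Lemma F and (5), the law $\mu$ of $x_t$ given $\mathcal F_s$ satisfies
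$$\operatorname{err}(\mu,\bar x_{s_0})\le2n\Big(\frac2B+\frac{Cw}L+\frac1g\Big).$$
By convexity, the same bound holds for the law of $x_t$ given $\mathcal F_{s_0}$.

At most $w$ rounds of the block remain, and for these we use (4). Averaging over the block gives
$$\operatorname{err}(Y_g,\bar x_{s_0})\le2n\Big(\frac2B+\frac{(C+1)w}L+\frac1g\Big)\le2n\Big(\frac3B+\frac1g\Big).$$

Apply Proposition B to $X_1,\dots,X_B$. Its error terms satisfy $\eta_g=(g-1)\operatorname{err}(Y_g,\bar x_{s_0})\le8n$, so
$$\mathbb E\operatorname{gap}(\bar x_{BL})\le\tau\ln|Z|+\frac{\frac72W\ln q+8n}{\ln B}.$$
Fewer than $B$ rounds remain. Since the gap is convex and lies in $[0,n]$, they add at most $nB/T\le n/\ln B$. ∎

## 6. What remains open

For network games, Theorems 1 and 2 determine the worst-case exponent up to a constant factor under arbitrary tie-breaking. For two players, Theorems 1 and 3 place the exponent of $N$ between orders $\varepsilon^{-1/2}$ and $\varepsilon^{-1}$, and I have not closed that gap.

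In Theorem 4, the constant for planar and lattice networks is independent of the number of agents but doubly exponential in $1/\varepsilon$. I do not claim that this dependence is optimal. The independent-revision and Markov-game variants of Team-FP are not treated here.
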